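\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\fL}{\mathfrak L}
\newcommand{\one}{\mathbf 1}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[Segal's axioms for $N=2$ theories]{Segal's axioms for unitary rational $N=2$ superconformal field theories in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
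Every unitary strongly rational $N=2$ vertex operator superalgebra with unitary modules defines a full, reflection positive $N=(2,2)$ superconformal field theory in the sense of Segal. The theory assigns a line of trace class operators to every $N=(2,2)$ super Riemann surface with tubes, of any genus and with arbitrary odd moduli, compatibly with sewing. Examples are the $N=2$ minimal models and their tensor products. The same proof gives Segal theories for ordinary vertex operator algebras, including the Ising, Wess--Zumino--Witten and Moonshine models. Along the way we prove finiteness, convergence of sewing and factorization for chiral blocks on all $N=2$ super Riemann surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Barron \cite{B2} described the moduli space of $N=2$ super-Riemann spheres with tubes as a first step towards constructing $N=2$ superconformal field theories in the sense of Segal \cite{S}. We construct such theories in all genera.

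\subsection{Previous results}
With supersymmetry, the genus zero correspondence between geometry and algebra is due to Barron for $N=1$ \cite{B1}. Heluani \cite{He} defined vertex algebra bundles and blocks on supercurves, and Heluani and Van Ekeren \cite{HVE} treated $N=2$ characters in genus one.

Without supersymmetry, the chiral theory is known in all genera. Factorization is due to Damiolini, Gibney and Tarasca \cite{DGT}, and convergence of sewing to Gui \cite{G1}; see also \cite{GZ,DW}. Full rational theories were constructed in genus zero and one by Huang and Kong \cite{HK}. In all genera they were constructed at the level of modular tensor categories \cite{FFFS,FFRS}.

Segal's axioms for operators on Hilbert space are known for free fields (see \cite{T}) and for Liouville theory \cite{GKRV}. Henriques and Tener \cite{HT} recently obtained the genus zero vacuum sector for every conformal net, and they announce later work on full theories. Huang's survey \cite{H3} describes the construction of theories satisfying Segal's axioms as a main goal of the subject.

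To our knowledge, Theorem \ref{A} below is new both with and without supersymmetry, and Theorem \ref{B} is new for $N=2$.

\subsection{Surfaces}
Let $\Lambda$ be a finite-dimensional Grassmann algebra with maximal ideal $\Lambda^+$. A \emph{line} in a $\Lambda$-module is a free direct summand of rank one. We use the Koszul sign rule and usually write formulas for even elements.

An \emph{$N=2$ surface} $X$ is a compact, possibly disconnected, $(1|2)$-dimensional complex supermanifold over $\Lambda$ with a superconformal atlas. That is, the charts are $\zeta=(z,\theta^+,\theta^-)$, and transition maps rescale each of the operators $\partial_{\theta^\pm}+\theta^\mp\partial_z$ \cite{B2}.

The reduction $X_0$ modulo $\Lambda^+$ is \emph{split}: its transition maps are $(f(z),g^+(z)\theta^+,g^-(z)\theta^-)$ with $g^+g^-=f'$. Thus $X_0$ is a Riemann surface $C$ with line bundles $L^\pm$, framed by $\theta^\pm$, such that $L^+\otimes L^-=K$ is the canonical bundle. The \emph{degree} of a component is $\frac12(\deg L^+-\deg L^-)$. All degrees occur, even in genus zero \cite{B3}, and all are allowed.

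A \emph{puncture} is a germ of a chart at a point $z=0$. It is a \emph{tube} if the chart extends to $|z|<r$ for some $r>1$. The discs of tubes are required to be disjoint from each other and from other punctures. Put
\[
I(\zeta)=(1/z,\,i\theta^+/z,\,i\theta^-/z),\qquad t\cdot\zeta=(t^2z,t\theta^+,t\theta^-),\qquad \pi=I^2 .
\]
To \emph{sew} an ordered pair of tubes $(y',y'')$, remove their open unit discs and glue by $\zeta''=I(\zeta')$. The result is written $X^\sharp$. Let $\PP_t$ be the standard sphere with punctures $t^{-1}\cdot\zeta$ at $0$ and $I\zeta$ at $\infty$. They are tubes if $0<t<1$.

The conjugate surface $\overline X$ has charts $(\bar z,\bar\theta^-,\bar\theta^+)$. Conjugation fixes the generators of $\Lambda$ and preserves the order of products. It takes $I$ to $I^{-1}$.

A \emph{worldsheet} $\Sigma=(X^L,X^R)$ is a pair of $N=2$ surfaces with tubes, together with an isomorphism $X^R_0\cong\overline{X^L_0}$ matching the tubes. The nilpotent moduli of $X^L$ and $X^R$ are independent. Topologically, we regard $\Sigma$ as $C$ with the open unit discs removed. We use three constructions.
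\begin{itemize}
\item To sew $\Sigma$ along $(y',y'')$, sew $X^L$ along $(y',y'')$ and $X^R$ along $(y'',y')$.
\item The reflected worldsheet $\overline\Sigma$ is $(\overline{X^L},\overline{X^R})$, with the tubes of $\overline{X^R}$ and the identification of reductions composed with $\pi$.
\item The standard annulus is $A_t=(\PP_t,\overline{\PP_t})$.
\end{itemize}

\subsection{Vertex algebras}
Let $V=\bigoplus_{n\in\frac12\mathbb N}V_n$ be a simple vertex operator superalgebra with $V_0=\C\one$, in which $V_n$ has parity $2n$. We call $V$ an \emph{$N=2$ algebra} if it contains $N=2$ Neveu--Schwarz generators $\omega,J,G^\pm$, and $J_0$ is diagonalizable with $J_0\equiv2L_0\pmod 2$. The last condition says that the group of coordinate changes in \cite[\S6]{B2} acts on $V$.

We call $V$ \emph{strongly rational} if it is self-dual and both $V$ and its even part are $C_2$-cofinite and regular. Regular means that every weak module is a direct sum of irreducible ordinary modules. There are then finitely many irreducible modules $M=\bigoplus_{k\in\frac12\mathbb N}M(k)$, with $M(0)\neq0$. The level $M(k)$ has parity $2k$ and $L_0$-eigenvalue $h_M+k$. We write $M'$ for the contragredient module and $\langle\,,\rangle:M'\otimes M\to\C$ for the pairing, normalized in \eqref{dual} below.

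We call $V$ \emph{unitary} if $V$ and all its irreducible modules are unitary \cite{DL,AL}, compatibly with the $N=2$ structure. With the Koszul sign rule this reads as follows. There are a constant $\varepsilon=\pm i$ and an antilinear involutive automorphism $\Theta_V$ that fixes $\omega$, negates $J$ and exchanges $G^\pm$. Each irreducible $M$ has a positive definite inner product and an even antilinear bijection $\Theta_M:M\to M'$ such that
\begin{equation}\label{unitary}
\Theta_M\,a_{(n)}=(\Theta_Va)_{(n)}\Theta_M,\qquad \langle\Theta_Mx,y\rangle=\varepsilon^{|x|}(x|y).
\end{equation}
Here $|x|\in\{0,1\}$ is the parity.

\subsection{Results}
Put $H=\bigoplus_MH_M$, where $H_M=M\otimes M'$ and $M$ runs over the irreducible modules. Let $E=L_0\otimes1+1\otimes L_0$. In Section \ref{blocks} we define the module $\cB(X;W)$ of chiral blocks, which are the solutions of the Ward identities of $V$ on $X$.

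\begin{mainthm}\label{A}
Let $V$ be a unitary strongly rational $N=2$ algebra. There are a nondegenerate even bilinear form $\beta$ on $H$ and an antilinear bijection $\Theta$ of $H$ with the following properties. To every worldsheet $\Sigma$ with $n$ tubes, at least one on each component, there is canonically attached a line $\ell(\Sigma)$ of $\Lambda$-valued functionals on $H^{\otimes n}$, such that:
\begin{enumerate}
\item \emph{(Ward identities and normalization.)} We have
\[
\ell(\Sigma)\subset\bigoplus_{M_1,\dots,M_n}\cB(X^L;M_1\otimes\dots\otimes M_n)\otimes\cB(X^R;M_1'\otimes\dots\otimes M_n').
\]
Disjoint unions give tensor products. The standard disc gives the vacuum, and $\ell(A_t)$ is generated by $\beta(u,t^{2E}v)$. In families, $\ell$ has local generators whose values are real-analytic in the moduli.
\item \emph{(Reflection positivity.)} There is a positive definite inner product on $H$ with $\beta(\Theta u,v)=\varepsilon^{|u|}(u|v)$. If $Z\in\ell(\Sigma)$, then $\overline{Z\circ(\Theta^{-1})^{\otimes n}}\in\ell(\overline\Sigma)$.
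\item \emph{(Trace class.)} Let $\mathcal H$ be the Hilbert completion of $H$. Divide the tubes into $p$ incoming and $q$ outgoing ones, and use $\beta$ to raise the outgoing indices. Then every coefficient of every $Z\in\ell(\Sigma)$ is a trace class operator $\mathcal H^{\otimes p}\to\mathcal H^{\otimes q}$.
\item \emph{(Sewing.)} Sew two tubes, on the same or on different components. Contraction with $\beta^{-1}$ converges absolutely and is an isomorphism $\ell(\Sigma)\to\ell(\Sigma^\sharp)$.
\end{enumerate}
The same holds for ordinary Riemann surfaces and any unitary strongly rational vertex operator algebra.
\end{mainthm}

Closed components are included at the end of Section \ref{end}. As in \cite{S}, operators are attached to surfaces up to a scalar, which is the conformal anomaly. We treat the diagonal theory and analytic boundary parametrizations, and we do not compare $\ell$ with a determinant line.

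The theorem applies to the $N=2$ minimal models with $c=3k/(k+2)$, $k\ge1$, and to their tensor products; see \cite{Ad} and \cite[\S4]{DNR}. Without supersymmetry it applies to the unitary Virasoro minimal models, affine algebras at positive integer level, lattice algebras and the Moonshine module \cite{DLM,DL}.

The chiral part of the construction does not need unitarity. Let $\Omega_k\in M(k)\otimes M'(k)$ be the tensor inverse to $\langle\,,\rangle$.

\begin{mainthm}\label{B}
Let $V$ be a strongly rational $N=2$ algebra. Let $X$ be any $N=2$ surface whose punctures are labelled by irreducible modules.
\begin{enumerate}
\item $\cB(X;W)$ is free of finite rank over $\Lambda$, with reduction $\cB(X_0;W)$. In holomorphic families these modules form a holomorphic vector bundle.
\item Evaluation on $\one$ at an extra puncture is an isomorphism $\cB(X;W\otimes V)\to\cB(X;W)$.
\item Let $\psi\in\cB(X;W\otimes M\otimes M')$, with $M,M'$ at tubes $y',y''$. The series $\sum_kt^{2k}\psi(w\otimes\Omega_k)$ converges on a disc of radius greater than $1$, locally uniformly in families. Its value at $t=1$ defines an isomorphism
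\[
\bigoplus_M\cB(X;W\otimes M\otimes M')\xrightarrow{\ \sim\ }\cB(X^\sharp;W).
\]
For several pairs of tubes, the multiple series converges absolutely on a polydisc with radii greater than $1$.
\end{enumerate}
\end{mainthm}

\subsection{Method}
We realize the odd moduli as a unipotent twisting of the vertex algebra bundle on the ordinary curve $C$. Theorem \ref{B} is then proved by adapting the finiteness and semicontinuity arguments of \cite{DGT}, and the differential equation and dual tensor product arguments of \cite{G1,G2}.

For Theorem \ref{A} we take the vacuum block of the handlebody $\Sigma\times[0,1]$ on the double of $\Sigma$. The use of doubles and of extra holes goes back to the categorical work \cite{FFFS,FFRS}. Here two extra holes reduce the sewing axiom to a statement about three fixed tori with no odd moduli.

We write the proofs for $N=2$. For ordinary vertex operator algebras, delete $\theta^\pm$, $J$, $G^\pm$, degrees and framings throughout.

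\section{Chiral blocks}\label{blocks}

\subsection{The bundle}
On an open subset of $\C$ put $\cV=V\otimes\cO\otimes\Lambda$. Let $d=(\partial_z+L_{-1})dz:\cV\to\cV\otimes K$. A meromorphic section $\sigma=a f(z)dz$ defines, at each point $p$ and on every module, the operator
\[
\sigma_p=\operatorname{Res}_{z=p}f(z)Y(a,z-p)\,dz .
\]
Let $\hat\sigma$ be the meromorphic endomorphism of $\cV$ whose value at a regular point $p$ is $\sigma_p$. It commutes with $d$. Translation covariance and the commutator formula say that
\begin{equation}\label{comm}
(ds)_p=0,\qquad[\sigma_p,\tau_p]=(\hat\sigma\tau)_p .
\end{equation}
Write $a[m]=a\,z^{\wt a-1+m}dz$ for $m\in\mathbb Z+\wt a$, and extend linearly in $a$. We call this a mode of degree $m$. Acting at $0$, it lowers $L_0$ by $m$.

A superconformal vector field has the form $\xi=L(f)+J(g)+G^+(\psi^+)+G^-(\psi^-)$. Here $L(z^{n+1})$, $J(z^n)$ and $G^\pm(z^n)$ are the superderivations $L_n,J_n,G^\pm_{n-1/2}$ of \cite[\S6]{B2}; in particular $L(f)=-f\partial_z+\cdots$. Put
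\[
\xi^\natural=(f\omega+gJ+\psi^+G^++\psi^-G^-)\,dz,\qquad\hat\xi=\widehat{\xi^\natural}.
\]
By the Neveu--Schwarz relations, $\hat\xi\eta^\natural\equiv[\xi,\eta]^\natural$ modulo $d\cV$ and multiples of $\one\,dz$. Hence $\xi\mapsto\hat\xi$ is a Lie homomorphism. With $f_0=f\bmod\Lambda^+$, define
\[
\Lie_\xi(s\,dz)=\hat\xi(s)\,dz-d(f_0s).
\]

\begin{lem}\label{change}
Superconformal isomorphisms $\rho$ act on $\cV$ by bundle maps $\rho^*$ covering the reduced maps. This action respects composition, commutes with $d$, fixes $\one$, and has the following properties.
\begin{enumerate}
\item[(a)] $\rho^*\circ\sigma_{\rho(p)}=(\rho^*\sigma)_p\circ\rho^*$ on fibres, for meromorphic $\sigma$.
\item[(b)] Let $\delta$ be the derivative in an even or odd parameter. If $[\delta,\rho^*]=\xi\rho^*$ on functions, then $[\delta,\rho^*]=\Lie_\xi\rho^*$ on $\cV\otimes K$.
\item[(c)] $\rho^*$ carries $\hat\xi$ and $\Lie_\xi$ to the corresponding operators for $\rho^*\xi$.
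\end{enumerate}
\end{lem}

\begin{proof}
For split $\rho$ this is Huang's change of variables formula together with its extension to gauge transformations \cite{H1}, \cite[Ch.~6 and \S7.1]{FBZ}. We recall why it applies. Split germs fixing a point form an extension of the torus $\{(g^+(0),g^-(0))\}$ by a pro-unipotent group. The operators $L_n,J_n$ with $n\ge0$ integrate to an action of this group on $V$, because $L_0\pm\frac12J_0$ have integer eigenvalues. At $p$, the map $\rho^*$ is the action of the recentred germ of $\rho$. Its derivative is $\Lie_\xi$, which is (b). The other identities hold infinitesimally by \eqref{comm} and the Neveu--Schwarz relations. They follow because the group is connected.

A general $\rho$ factors uniquely on functions as $\rho^*=e^\eta\rho_0^*$. Here $\rho_0$ is its reduction, and $\eta$ is an even superconformal vector field with coefficients in $\Lambda^+$. Define $\rho^*=e^{\hat\eta}\rho_0^*$ on $\cV$; the exponential is a finite sum. Composition is respected by (c) for split maps and the Campbell--Hausdorff formula.

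For the factor $e^\eta$, property (a) follows from \eqref{comm}. Properties (b) and (c) follow from the universal Lie formulas for the derivative and the adjoint action of an exponential, since $\xi\mapsto\hat\xi$ is a homomorphism and $\hat\eta$ is $\cO$-linear and commutes with $d$.
\end{proof}

So an $N=2$ surface defines a bundle $\cV$ on the ordinary curve $C$. Let $\cV^n$ be spanned by the elements $a\otimes\lambda$ with $\wt a-\deg\lambda\le n$. The operator $\hat\eta$ raises $\wt$ by at most one and $\deg$ by at least one. Thus the $\cV^n$ are subbundles of finite rank with union $\cV$.

By $\cO$-linearity and scaling, the gluing $\zeta''=I(t^{-1}\cdot\zeta')$ acts on modes by
\begin{equation}\label{inv}
a[m]'=t^{2m}a^\dagger[-m]''.
\end{equation}
Here $a\mapsto a^\dagger$ is invertible and preserves parity and the weight filtration. The contragredient module is characterized by
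\begin{equation}\label{dual}
\langle a^\dagger[-m]x',x\rangle+\langle x',a[m]x\rangle=0 .
\end{equation}
Equivalently,
\begin{equation}\label{omega}
(a[m]\otimes1)\Omega_k+(1\otimes a^\dagger[-m])\Omega_{k-m}=0 .
\end{equation}

\subsection{Definition of blocks}
Let $\x=\{x_1,\dots,x_n\}$ be punctures meeting every component of $X$. Label them by irreducible modules $W_i$, and put $W=\bigotimes W_i$.

Let $\fL$ be the space of meromorphic sections of $\cV\otimes K$ with poles only in $\x$. It acts on $W\otimes\Lambda$ by $\sigma w=\sum_i\sigma_{x_i}w$, computed in the charts of the punctures. Define
\[
Q=(W\otimes\Lambda)/\fL(W\otimes\Lambda),\qquad\cB(X;W)=\Hom_\Lambda(Q,\Lambda).
\]
Disjoint unions give tensor products of the modules $Q$.

A family over a closed polydisc $\Delta$ means a holomorphic family over a neighbourhood of $\Delta$. Its sections are germs along the preimage of $\Delta$. We define $\fL$ and $Q$ for a family in the same way, over the ring $R=\cO(\Delta)\otimes\Lambda$.

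We use relative Serre vanishing \cite[Ch.~IV, Thm.~2.1]{BS}, combined with Cartan's Theorem B.

\medskip
\noindent\textbf{(V)} \emph{Let $\mathcal C\to\Delta$ be a proper family of smooth or nodal curves, and let the sections $\x$ meet every irreducible component of every fibre in smooth points. For every coherent sheaf $\cF$, we have $H^1(\mathcal C,\cF(k\x))=0$ for all large $k$.}
\medskip

In particular, a surjection of coherent sheaves is surjective on global sections once poles along $\x$ are allowed. Hence $Q$ commutes with restriction to a smooth fibre and with reduction modulo $\Lambda^+$.

\section{Finiteness and the connection}

The first lemma is a standard consequence of $C_2$-cofiniteness; compare \cite{Bu}. Let $U$ be a graded complement of $C_2(V)+\C\one$ in $V$. It is finite-dimensional.

\begin{lem}\label{c2}
Fix an irreducible module $M$ and a number $m$. Then $M(k)\subset\sum_{a\in U,\,j\ge m}a[-j]M$ for all large $k$.
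\end{lem}

\begin{proof}
Let $F_pM$ be spanned by the vectors $a^1[m_1]\cdots a^l[m_l]x$ with $x\in M(0)$ and $\sum\wt a^i\le p$. Modes supercommute on $\gr M$. Those of positive degree kill $M(0)$, so they act on $\gr M$ by zero.

On $\gr M$ the field of $L_{-1}a$ is zero, and the field of $a_{(-1)}b$ is the product of the fields of $a$ and $b$. So the fields define an algebra homomorphism from $V/C_2(V)$. Elements of positive weight in this algebra are nilpotent. The coefficients of a nilpotent Laurent series over a supercommutative ring are nilpotent.

Thus $\gr M$ is generated from $M(0)$ by the supercommuting nilpotent operators $a[-j]$, with $a\in U$ and $j\ge0$. Its quotient by the images of those with $j\ge m$ is finite-dimensional. Induction on the filtration gives the claim for $M$.
\end{proof}

\begin{lem}\label{finite}
For any family over $\Delta$, the $R$-module $Q$ is finitely generated.
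\end{lem}

\begin{proof}
Choose $n$ with $U\subset\cV^n$, and apply (V) to $\cV^n\otimes K$. We get $k_0$ with the following property. For all $a\in U$, $i$ and $j$, there is a section $\sigma\in\fL$ of $\cV^n\otimes K$ that equals $a[-j]$ at $x_i$ and $0$ at the other punctures, up to poles of order at most $k_0$.

The error terms raise the level by at most a constant $m_0$ independent of $j$. Apply Lemma \ref{c2} with $m>m_0$. Every vector of sufficiently high total level is then congruent to an $R$-linear combination of vectors of lower level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1)]
Let $\delta$ be an even or odd coordinate derivation of $R$. Choose an atlas containing the charts of the punctures. The equations $[\delta,\rho_{\alpha\beta}^*]=\xi_{\alpha\beta}\rho_{\alpha\beta}^*$ define a cocycle of superconformal vector fields. The sheaf of such fields has a finite filtration with line bundle quotients. By (V), after refining the cover, $\xi_{\alpha\beta}=\xi_\alpha-\xi_\beta$ with poles only along $\x$.

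Let $\Xi=\sum_i(\xi_i^\natural)_{x_i}$, where $\xi_i$ belongs to the chart of $x_i$. For $\sigma\in\fL$, the sections $\delta\sigma_\alpha-\Lie_{\xi_\alpha}\sigma_\alpha$ glue by Lemma \ref{change}. By \eqref{comm}, the resulting element of $\fL$ acts on $W\otimes R$ as $[\delta-\Xi,\sigma]$. So $\delta-\Xi$ descends to $Q$. Dually, if $\psi$ is a holomorphic family of blocks, then so is
\begin{equation}\label{conn}
\nabla\psi=\delta\psi+\psi\circ\Xi .
\end{equation}

Choose minimal homogeneous generators of a stalk of $Q$. The coefficients of all relations among them generate a proper ideal of the local ring. Applying $\delta-\Xi$ to a relation shows that this ideal is stable under every $\delta$. It is therefore zero, and the stalk is free.

By Lemma \ref{finite} these generators generate $Q$ on a smaller polydisc. By the identity theorem they satisfy no relation there. So $Q$ is locally free. Since $Q$ commutes with restriction and reduction, the assertion follows.
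\end{proof}

\section{Convergence of sewing}\label{convergence}

In this section and the next, $\x$ meets every component of $X$, and $y',y''$ are two further tubes with discs of radius $r>1$. We allow $X$ to vary over $\Delta$. Fix $1<r_0<r_1<r$.

For $|t|\le r_0$, form the sewn family from two open pieces:
\begin{itemize}
\item the \emph{outer region}, which is $X$ with the discs $|z'|\le r_1$ and $|z''|\le r_1$ removed;
\item the \emph{neck} $\{z'z''=t^2,\ |z'|<r,\ |z''|<r\}$, with charts related by $\zeta''=I(t^{-1}\cdot\zeta')$.
\end{itemize}
They overlap in two disjoint annuli. The fibre at $t=1$ is $X^\sharp$, and the fibre at $t=0$ is nodal.

Extend $\cV^n\otimes K$ across the node to the sheaf $\cF^n$ generated by the modes $a[m]'$ and $a[m]''$ with $m\ge0$. By \eqref{inv}, the part with $a$ of integer weight is free on the $a[0]'$. The part with $a$ of half-integer weight is a sum of copies of the ideal $(z',t)$, multiplying the $a[-\frac12]'$. So $\cF^n$ is coherent. Its sections on the neck have the form
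\begin{equation}\label{neck}
\sum_{m\ge0}a_m[m]'+\sum_{m>0}b_m[m]'',
\end{equation}
with coefficients holomorphic in $t$ and on $\Delta$.

Define $\fL$ and $Q$ for this family using the sheaves $\cF^n$. The proof of Lemma \ref{finite} applies unchanged. So finitely many vectors $w_1,\dots,w_N$ generate $Q$ over all of $\Delta\times\{|t|\le r_0\}$.

Let $\psi$ be a holomorphic family in $\cB(X;W\otimes M\otimes M')$. Define the formal series
\[
\Omega(t)=\sum_kt^{2k}\Omega_k,\qquad F_\psi(w)=\psi(w\otimes\Omega(t)).
\]
Let $\sigma$ be a section on the outer region, with poles along $\x$. Say that $\sigma$ has \emph{jump} $j\in\C$ if it differs from some section \eqref{neck} by $j\,\omega[0]'$ on the first annulus and by $0$ on the second. Elements of $\fL$ have jump $0$. By (V), a section of jump $1$ exists.

For a section of jump $j$ we claim that
\begin{equation}\label{ode}
F_\psi(\sigma w)=-j\,\bigl(h_M+\tfrac12t\partial_t\bigr)F_\psi(w).
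\end{equation}
Indeed, by \eqref{inv} and \eqref{neck}, each Taylor coefficient of $\sigma$ in $t$ extends to $X$ with poles only at $\x,y',y''$. So $\psi$ vanishes on its image. Each term of \eqref{neck}, acting through its two expansions, kills $\Omega(t)$ by \eqref{omega}. The sum of these terms converges $t$-adically. Only $jL_0$ acting on $M$ remains, which proves \eqref{ode}.

Taking $j=0$ shows that $F_\psi$ factors through $Q$. Taking $j=1$ shows that the vector $F=(F_\psi(w_i))_i$ satisfies
\[
t\partial_tF=A(t)F,
\]
with $A$ holomorphic on $\Delta\times\{|t|\le r_0\}$.

Write $F=\sum F_lt^l$ and $u_l=r_0^l\sup_\Delta\|F_l\|$. Cauchy's estimates for $A$ give a constant $C_0$ with
\[
(l-C_0)u_l\le C_0\sum_{k<l}u_k .
\]
So $u_l$ grows at most polynomially. Hence every $F_\psi(w)$ converges for $|t|<r_0$, uniformly on $\Delta$. For $t\ne0$ the sum is a block on the fibre, because $Q$ commutes with restriction to smooth fibres.

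For several pairs of tubes, sew one pair at a time and include the earlier parameters $t_i\neq0$ in the base. The iterated sum is then bounded on a torus $|t_1|=|t_2|=\dots=r'$ with $r'>1$. Cauchy's estimates give absolute convergence of the multiple series inside this torus. In particular, the order of sewing does not matter.

\section{Factorization}

The maps in Theorem \ref{B}(2) and (3) are maps of free $\Lambda$-modules, compatible with reduction. By Nakayama's lemma we may take $\Lambda=\C$ in this section.

Let $\y$ be a finite set of punctures disjoint from $\x$. Let $\fL_\y$ be the space of meromorphic sections with poles in $\x\cup\y$. It acts on $W$ through the expansions at $\x$. Let $\fL_\y^k$ consist of the sections whose expansions at $\y$ contain only modes of degree at least $k$. Following \cite{G2}, put
\[
\mathcal N=\{\phi\in W^*:\ \phi(\fL^k_\y W)=0\text{ for some }k\}.
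\]
By (V), any Laurent polynomials at $\y$ are the expansions of some $\sigma\in\fL_\y$, up to modes of arbitrarily high degree. Let them act on $\mathcal N$ by $\sigma_\y\phi=-\phi\circ\sigma$.

Degrees of modes add under brackets, so this action preserves $\mathcal N$. We obtain fields $Y_y(a,z)$ on $\mathcal N$ for each $y\in\y$. They satisfy the commutator formula, and fields at different points supercommute.

\begin{prop}\label{module}
Each $Y_y$ makes $\mathcal N$ a weak $V$-module.
\end{prop}

\begin{proof}
Fix $\phi\in\mathcal N$ and $w\in W$. Consider the series $\phi(Y_{W_i}(v,z)w)$ at $x_i$ and $(Y_y(v,z)\phi)(w)$ at $y$. Their total residue against any element of $\fL_\y$ is zero. Apply the strong residue theorem \cite[\S9.2]{FBZ} to each $\cV^n$. It shows that these series are the expansions of a unique meromorphic section $v\mapsto\langle\phi|v|w\rangle$ of $\cV^*$, holomorphic off $\x\cup\y$. For $v=\one$ this function is the constant $\phi(w)$. Hence $Y_y(\one,z)=1$.

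Let $p\notin\x\cup\y$ and $v\in\cV_p$. For a section $\sigma$ with poles in $\x\cup\y\cup\{p\}$, put
\[
e(p)=\langle\sigma_\y\phi|v|w\rangle+\langle\phi|\sigma_pv|w\rangle+\langle\phi|v|\sigma w\rangle .
\]
By Lemma \ref{change}(a), this does not depend on the chart at $p$. We show that it always vanishes.

Let $p$ vary in a closed coordinate disc $\Delta$ that either avoids $\x\cup\y$ or meets it only at its centre. A \emph{kernel} is a section $\sigma(z,p)$ on $C\times\Delta$ with poles only at $z\in\x\cup\y$ and $z=p$. By (V), any section given for one value of $p$ extends to a kernel. For a kernel and a constant $v\in V$, the function $e(p)$ is holomorphic, except for a possible pole at a centre in $\x\cup\y$.

Suppose that the centre lies in $\x\cup\y$. Let $\sigma^>$ and $\sigma^<$ be the expansions of the kernel in $|z|>|p|$ and $|z|<|p|$. Set
\[
\mathcal J=\sigma^>_0\,Y(v,p)-Y(v,p)\,\sigma^<_0-Y(\sigma_pv,p).
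\]
The Jacobi identity is the assertion that $\mathcal J=0$ for all $\sigma=a\,z^m(z-p)^n\,dz$.

The Taylor coefficients of the kernel in $p$ lie in $\fL_\y$. Apply the rule $\sigma_\y\phi=-\phi\circ\sigma$ to them. The contributions of the other punctures cancel, and the Laurent series of $e$ is
\[
-\phi(\mathcal Jw)\quad\text{if the centre is }x_i,\qquad\quad -(\mathcal J\phi)(w)\quad\text{if the centre is }y .
\]

Since $W_i$ is a module, $e$ vanishes near $x_i$ for all data. If $e$ vanishes for all data on an open subset of a disc $\Delta$, it does so on all of $\Delta$, by extension to kernels and the identity theorem. Every component contains some $x_i$, so $e$ vanishes everywhere. Therefore $\mathcal J\phi=0$ for every kernel centred at $y$.

By (V), there is a kernel that differs from $a\,z^m(z-p)^n\,dz$ by a section holomorphic near $(y,y)$. For a holomorphic section, $\mathcal J=0$ is the commutator formula, which we already know. This proves the Jacobi identity on $\mathcal N$.
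\end{proof}

By the definitions, the blocks with additional labels $M_y$ at the points of $\y$ are exactly the module maps $\bigotimes_yM_y\to\mathcal N$.

\begin{proof}[Proof of Theorem \ref{B}(2)]
Take $\y$ to be one point. Then $\cB(X;W)$ is the space of vectors in $\mathcal N$ killed by all $a_{(n)}$ with $n\ge0$. Evaluation on $\one$ identifies $\Hom_V(V,\mathcal N)$ with this space of vacuum-like vectors \cite{Li}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(3)]
Convergence was proved in Section \ref{convergence}. Take $\y=\{y',y''\}$. By regularity,
\begin{equation}\label{decomp}
\mathcal N=\bigoplus_{M_1,M_2}\cB(X;W\otimes M_1\otimes M_2')\otimes M_1\otimes M_2'.
\end{equation}

Let $Q_t$ be the fibre at $t$ of the module $Q$ of Section \ref{convergence}. Consider a section in $\fL_\y$ that has only modes of degree $\ge0$ at $\y$, and whose zero modes are $a[0]'$ and $a^\dagger[0]''$. It lifts to $\cF^n$ near the node by \eqref{neck}. By (V) it lifts to the whole family.

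Hence $Q_0^*\subset\mathcal N$. Its elements are killed by all modes of positive degree at $y'$ and $y''$, and by all $a[0]'+a^\dagger[0]''$.

The vectors of an irreducible module killed by all modes of positive degree form its top level. The top levels are irreducible and pairwise non-isomorphic under the zero modes \cite{Z,KW}. So, by Schur's lemma and \eqref{decomp},
\[
Q_0^*\subset\bigoplus_M\cB(X;W\otimes M\otimes M')\otimes\Omega_0 .
\]
Let $n_0$ be the dimension of the right side. Nakayama's lemma gives $\dim Q_t\le n_0$ for small $t$. By part (1), $\dim Q_t$ is constant for $t\ne0$. Thus $\dim\cB(X^\sharp;W)\le n_0$.

Now let $\psi$ run through bases of the spaces $\cB(X;W\otimes M\otimes M')$. The $n_0$ functionals $F_\psi|_{t=0}=\psi(\,\cdot\otimes\Omega_0)$ are linearly independent by \eqref{decomp}. So the functionals $t^{2h_M}F_\psi$ are independent for small $t>0$. By \eqref{ode}, they all solve the same linear differential system on $(0,1]$. Hence they are independent at $t=1$, and sewing is an isomorphism.
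\end{proof}

If a component has no puncture, define its blocks by adding punctures labelled $V$. Part (2) identifies the results of different choices canonically, since evaluations on $\one$ commute with each other. They also commute with sewing. So Theorem \ref{B} holds with no condition on the punctures.

\section{Framed curves and tori}

A \emph{seam} on $X$ is an annular chart $\zeta$ around a simple closed curve $\gamma=\{|z|=1\}$. Cut along $\gamma$ and attach two discs, with charts $\zeta$ and $I\zeta$. This exhibits $X$ as a sewn surface. Theorem \ref{B} then gives projectors $\Pi_\gamma^M$ on the blocks of $X$, with $\sum_M\Pi^M_\gamma=1$. Projectors of disjoint seams commute.

The \emph{framing} of a seam is the homotopy class of the section $\theta^+/\theta^-$ of the line bundle $\mathcal A=L^+\otimes(L^-)^{-1}$ along $\gamma$. It determines the homotopy class of $\theta^+$, since $\theta^+\otimes\theta^-=dz$. The degree of a capped piece is half the Chern number of $\mathcal A$ relative to the framings.

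Every analytic simple closed curve carries a seam, with $\theta^+$ in any prescribed homotopy class. To see this, choose a split chart on an annulus. Lift it through the powers of $\Lambda^+$, using that superconformal vector fields have no $H^1$ on a Stein set. The same argument on a Stein neighbourhood extends a seam to nearby fibres of a family. This is why no Ramond sector is needed for $N=2$.

\begin{lem}\label{seams}
\begin{enumerate}
\item[(a)] On a sphere of degree zero, the blocks with two labels $M,N$ form a line if $N\cong M'$, and vanish otherwise. Extra labels $V$ do not change this.
\item[(b)] On a closed surface, $\Pi^M_\gamma$ depends only on the isotopy class of the oriented framed curve. The projector $\Pi^V_\gamma$ does not depend on the orientation.
\item[(c)] In a one-parameter family of closed split surfaces with seams, the connection \eqref{conn} preserves every $\im\Pi_\gamma^M$.
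\end{enumerate}
\end{lem}

\begin{proof}
(a) By Theorem \ref{B}(1), we may reduce modulo $\Lambda^+$ and deform the germs of charts to those of $\PP_1$. There the claim is \eqref{dual} and Schur's lemma.

(b) Suppose that two disjoint seams bound an annulus across which their framings agree. Factorize along both. The capped annulus is a sphere of degree zero, so by (a) the two decompositions coincide. If the orientations are opposite, the labels are dualized. Any isotopy can be broken into such steps by inserting parallel curves.

(c) Use auxiliary vacuum punctures away from the seam. Let $b$ be the parameter and $\delta=\partial_b$. Let $\psi$ be a holomorphic section of $\im\Pi^M_\gamma$, sewn from a section $\chi$ on the cut family. Adjoin odd generators $\eta_1,\eta_2$ and put $\nu=\eta_1\eta_2$.

Substituting $b+\nu$ for $b$ gives a surface $X'$ with transition maps $(1+\nu\xi_\alpha)\rho_{\alpha\beta}^*(1-\nu\xi_\beta)$. So $X'$ is isomorphic to $X_b$ away from the punctures. By \eqref{comm}, the map $\phi\mapsto\phi\circ(1-\nu\Xi)$ identifies the blocks of $X_b$ with those of $X'$. It commutes with sewing along the seam transported from $X_b$. By (b), it commutes with $\Pi_\gamma^M$.

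This map sends $\psi+\nu\nabla\psi$ to $\psi+\nu\delta\psi$. The same computation on the cut family shows that $\chi+\nu\delta\chi$ is a block on the cut surface of $X'$. It sews to $\psi+\nu\delta\psi$, which therefore lies in $\im\Pi^M_\gamma$. Hence $\nabla\psi\in\im\Pi_\gamma^M$.
\end{proof}

From now on $V$ is unitary. We use the following known form of modular invariance. Let $Z_M(a,\tau)=\tr_M\,a[0]\,q^{L_0-c/24}$ for even $a$, where $q=e^{2\pi i\tau}$. If $a$ has weight $k$ in Zhu's cylinder grading, then
\begin{equation}\label{S}
\tau^{-k}Z_V(a,-1/\tau)=S_{VV}\sum_Ms_MZ_M(a,\tau),\qquad S_{VV}\ne0,\quad s_M=s_{M'}>0 .
\end{equation}

The transformation law is proved in \cite{Z,DZ}. For vertex operator algebras, $s_M$ is the quantum dimension, and its positivity is proved in \cite{H2,DJX}. For superalgebras, the coefficients are twice the corresponding $S$-matrix entries of the even part \cite[\S\S6--7]{DNR}.

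These references assume that all irreducible modules other than $V$, including parity-twisted ones, have positive weight. For untwisted modules this follows from unitarity. Twisted modules are spectral flows of untwisted ones, because the parity is $(-1)^{J_0}$. The unitarity bound $L_0\pm\frac12J_0\ge0$ shows that their weights are at least $c/24>0$.

\begin{lem}\label{torus}
Let $T$ be a torus of degree zero, with seams $\gamma_1,\gamma_2$ crossing once. For every $M$, the projector $\Pi^M_{\gamma_1}$ maps the line $\im\Pi^V_{\gamma_2}$ isomorphically onto the line $\im\Pi^M_{\gamma_1}$.
\end{lem}

\begin{proof}
The images are lines by Lemma \ref{seams}(a). By Nakayama's lemma we may assume that $T$ is split.

Since $\deg L^+=0$, the two seams determine a homotopy class of smooth trivializations of $L^+$. The data are then given by a point $\tau$ of the upper half-plane and a point of $H^1(C,\cO)$. So they form a connected holomorphic family. By Lemma \ref{seams}(b) and (c), the rank of $\Pi^M_{\gamma_1}\Pi^V_{\gamma_2}$ is constant on this family.

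We may therefore assume that $L^+=L^-$ is the spin structure that is Neveu--Schwarz along both curves, and that the seams are geodesics with $\theta^+=\theta^-$. Place a vacuum puncture with a flat coordinate. Sewing the three-point block given by $Y_M$ produces the trace function. So $\im\Pi^M_{\gamma_1}$ is spanned by $Z_M(\,\cdot\,,\tau)$, and $\im\Pi^V_{\gamma_2}$ is spanned by the left side of \eqref{S}. All the coefficients in \eqref{S} are nonzero.
\end{proof}

\section{The vacuum line of the double}

Let $\Sigma$ be a worldsheet with a tube on every component. Its \emph{double} $D\Sigma$ is the closed $N=2$ surface obtained by sewing each tube of $X^L$ to the corresponding tube of $X^R$, in this order. By Theorem \ref{B},
\begin{equation}\label{double}
\cB(D\Sigma)=\bigoplus_{M_1,\dots,M_n}\cB(X^L;\textstyle\bigotimes M_i)\otimes\cB(X^R;\bigotimes M_i').
\end{equation}
So blocks on the double are functionals on $H^{\otimes n}$.

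Because $\bar I=I^{-1}$, the reduction of $D\Sigma$ has an antiholomorphic involution $\iota$ that exchanges the two halves and exchanges $L^\pm$. A \emph{meridian} is the double of a properly embedded arc in $\Sigma$.

\begin{lem}\label{framing}
Every meridian has a unique $\iota$-invariant framing. If $D\Sigma$ is cut along disjoint meridians with these framings, then every capped component has degree zero.
\end{lem}

\begin{proof}
The involution maps $\mathcal A$ antilinearly to $\mathcal A^{-1}$, so it preserves $\mathcal A$ as a topological line bundle. It reverses the direction of the meridian. It therefore acts by a reflection on the $\mathbb Z$-torsor of trivializations of $\mathcal A$ along the meridian, and fixes at most one class.

For existence, choose a smooth oriented coordinate $z$ in which the meridian is the unit circle, $\iota$ is $z\mapsto\bar z$, and $\Sigma$ lies in the upper half-plane. Let $e$ be a frame of $L^+$ along the circle. The function $u=(e\otimes\iota e)/dz$ satisfies $u(\bar z)=\overline{u(z)}$.

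On the boundary circle of a tube $\zeta_j$ we have $\iota\theta_j^+=i\theta_j^-/z_j$. There $e\otimes\iota e$ is a positive multiple of $i\,dz_j/z_j$, which is positive on the oriented boundary of $\Sigma$. So $u(1)$ and $u(-1)$ are both positive, and $u$ has even winding number. Multiplying $e$ by a power of $z$ makes the winding number zero. A seam with $\theta^+\simeq e$ then has $\theta^-\simeq\iota e$, so its framing is invariant.

Finally, $\iota$ reverses the orientation of each piece and preserves $\mathcal A$ with its framings. So the relative Chern number of each piece is zero.
\end{proof}

We always give meridians this framing. By Lemma \ref{seams}(b), the projector $\Pi^V_\gamma$ depends only on the isotopy class of the arc. Define
\[
\ell(\Sigma)=\bigcap_{\gamma\text{ a meridian}}\im\Pi^V_\gamma\ \subset\ \cB(D\Sigma).
\]
Call a finite system of disjoint arcs \emph{filling} if it cuts $\Sigma$ into discs.

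\begin{lem}\label{line}
$\ell(\Sigma)$ is a line. It is already the intersection over any one filling system.
\end{lem}

\begin{proof}
The meridians of a filling system cut $D\Sigma$ into spheres of degree zero. The intersection over this system is the summand of $\cB(D\Sigma)$ with all labels $V$. It is a line by Lemma \ref{seams}(a). Adding an arc gives a line contained in it, and hence the same line.

Any two filling systems are related by isotopies and by adding and deleting arcs, through filling systems. This is clear for discs and annuli. For other surfaces it follows from the connectivity of ideal triangulations under flips \cite{Ha}. So all filling systems give the same line. Every arc belongs to a filling system, which finishes the proof.
\end{proof}

We use the following consequence. If $\Sigma$ is cut along disjoint arcs, then $\ell(\Sigma)$ is obtained by sewing together, with labels $V$, the lines defined by filling systems of the pieces.

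\begin{lem}[Filling a hole]\label{hole}
Let $\Sigma_o$ be obtained from $\Sigma$ by adding a tube $o$. Evaluation on $\one\otimes\one$ at $o$ is an isomorphism $\ell(\Sigma_o)\to\ell(\Sigma)$.
\end{lem}

\begin{proof}
On the double, this evaluation takes the $V$-component along the seam $o$ and forgets the two resulting vacuum punctures.

Choose an arc with both ends on another boundary circle that cuts off an annulus around $o$. Its meridian cuts a torus $T$ off $D\Sigma_o$ and a sphere off $D\Sigma$. The remaining surface is the same in both cases.

On $T$ the line is $\im\Pi^V_\gamma$, for a meridian $\gamma$ crossing $o$ once. By Lemma \ref{torus}, its $V$-component along $o$ generates the blocks of the sphere. Now sew on the line of the remaining surface.
\end{proof}

Let $\mathsf p$ denote the parity operator on a module. The standard blocks on $\PP_1$ and on $\overline{\PP_1}$ are $\langle\,,\rangle$ and $\langle\mathsf p\,\cdot\,,\cdot\rangle$, since $I^{-1}=\pi I$. Their tensor product is a form $\beta_0:H_{M'}\otimes H_M\to\C$, given by
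\[
\beta_0(x'\otimes x'',\,y\otimes y')=(-1)^{|x''||y|}\langle x',y\rangle\,\langle\mathsf px'',y'\rangle .
\]
Contraction with its inverse is the sewing of Theorem \ref{B}, performed in both $X^L$ and $X^R$.

Given constants $\kappa=(\kappa_M)$, let $C_\kappa$ be contraction at $(y',y'')$ with $\beta_0^{-1}$, weighted by $\kappa_M$ when $y'$ carries $H_M$. It is a map $\cB(D\Sigma)\to\cB(D\Sigma^\sharp)$. On the double, it cuts along the two seams $y',y''$, keeps the components with dual labels, weights them, and sews the four punctures in the other pairing. By absolute convergence, it commutes with sewing along any seams disjoint from $y'$ and $y''$.

\begin{prop}\label{glue}
For each $r>1$ there are nonzero constants $\kappa_M$ with the following property. Suppose that the tubes $y',y''$ of $\Sigma$ have discs of radius $r$, and that every component of $\Sigma^\sharp$ has a tube. Then $C_\kappa$ maps $\ell(\Sigma)$ isomorphically onto $\ell(\Sigma^\sharp)$.
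\end{prop}

\begin{proof}
Fix $p\in(1,r)$ and a small $\varrho>0$, depending only on $r$. In each of the two collars $1<|z|<r$, add a tube with chart $\varrho^{-1}\cdot(z-p,\theta^+,\theta^-)$, on both $X^L$ and $X^R$. Call the new tubes $o',o''$, and the new worldsheets $\Sigma_o$ and $\Sigma_o^\sharp$. The map $C_\kappa$ commutes with evaluation at $o'$ and $o''$. By Lemma \ref{hole}, it suffices to prove the claim for $\Sigma_o$.

Take the arc from $o'$ to itself that runs around the collar along $|z'|=p$. Let $\gamma'$ be its meridian, and define $\gamma''$ in the same way. The doubled collars do not depend on $\Sigma$, so we can choose these two seams once and for all. Cutting along them gives
\[
D\Sigma_o\ \rightsquigarrow\ T'\sqcup T''\sqcup X^{\rm rest},\qquad
D\Sigma_o^\sharp\ \rightsquigarrow\ T^\sharp\sqcup X^{\rm rest}.
\]
The surface $X^{\rm rest}$ is the same in both cases. The surfaces $T',T'',T^\sharp$ are split tori of degree zero \emph{that do not depend on $\Sigma$}. Their punctures carry the label $V$.

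Let $\ell',\ell'',\ell^\sharp$ be the lines of these tori. Each is $\im\Pi^V$ for one meridian. It remains to choose $\kappa$ so that $C_\kappa(\ell'\otimes\ell'')=\ell^\sharp$.

Cutting $T'$ along $y'$, and $T''$ along $y''$, gives two spheres of degree zero. Cutting $T^\sharp$ along the left and right copies of the sewn circle gives the same two spheres. By Lemma \ref{seams}(a), $\cB(T^\sharp)$ is therefore a direct sum of lines indexed by $M$. The $M$th line is the tensor product of the lines of blocks on the two spheres.

By Lemma \ref{torus}, generators of $\ell'$, $\ell''$ and $\ell^\sharp$ have nonzero components for every $M$. So for each $M$ there is a unique nonzero $\kappa_M$ that matches the product of the first two components with the third.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{end}

\subsection*{The form and the inner product}
Put $\beta=s_M\beta_0$ on $H_{M'}\otimes H_M$. By Schur's lemma, we can scale the inner product of $M'$ so that $\Theta_M$ is antiunitary. Define
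\[
\Theta=\Theta_M\otimes\mathsf p\,\Theta_{M'}:H_M\to H_{M'} .
\]
For $u=y\otimes y'$, equation \eqref{unitary} and $\varepsilon^2=-1$ give
\begin{equation}\label{pos}
\beta_0(\Theta u,u)=(-1)^{|y||y'|}\varepsilon^{|y|}\varepsilon^{|y'|}\|y\|^2\|y'\|^2=\varepsilon^{|u|}\|y\|^2\|y'\|^2 .
\end{equation}
The same computation applies to two different vectors. So the inner product in (2) is $s_M$ times the tensor product inner product, and it is positive definite.

Let $e$ run through an orthonormal basis of $M(k)$. By \eqref{unitary},
\begin{equation}\label{onb}
\Omega_k=\sum_e\varepsilon^{-|e|}\,e\otimes\Theta_Me .
\end{equation}
It follows that $\Theta$ carries the tensor $\Omega_k$ of $M$ to the tensor $\Omega_k$ of $M'$.

\subsection*{Proof of (1)}
The inclusion is \eqref{double}, and the statement on disjoint unions is immediate. The double of the standard disc is a sphere, whose only block is the vacuum block.

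The double of $A_t$ is the torus with $q=t^4$. All its transition maps have $g^+=g^-$. So $\theta^+/\theta^-$ is a global $\iota$-invariant frame of $\mathcal A$, and it gives the framing of both the meridian and the boundary seams. This is the situation at the end of the proof of Lemma \ref{torus}. By \eqref{S}, the line $\ell(A_t)$ is generated by $\sum_Ms_Mq^{c/24}Z_M$.

By Lemma \ref{seams}(a), the $M$-component of this generator is a multiple of the functional $\beta_0(u,t^{2E}v)$ on $H_{M'}\otimes H_M$. We find the multiple by evaluating both torus blocks on the vacuum. The component gives $s_M\tr_Mq^{L_0}$. By \eqref{pos} and \eqref{onb}, the sewn functional gives
\[
\sum_k\beta_0(\Theta\Omega_k,t^{2E}\Omega_k)=\tr_Mq^{L_0}.
\]
So the multiple is $s_M$, and $\ell(A_t)$ is generated by $\beta(u,t^{2E}v)$.

Now let $X^L_b$ and $X^R_{b'}$ be holomorphic families that form worldsheets when $b'=\bar b$. Their doubles form a holomorphic family in $(b,b')$. Extend the seams of a filling system to this family. By Theorem \ref{B}, they cut out a holomorphic line bundle, and the decomposition \eqref{double} is holomorphic. Restricting a local generator to $b'=\bar b$ gives real-analytic dependence.

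\subsection*{Proof of (2)}
The map $\Theta_V$ acts on $\omega,J,G^\pm$ as conjugation acts on superconformal vector fields. So it identifies the bundle $\cV$ of $X$ antilinearly with that of $\overline X$. Hence every block $\psi$ on $X$, with labels $W_i$, gives a block
\[
\bar\psi=\overline{\psi\circ\textstyle\bigotimes\Theta_{W_i}^{-1}}
\]
on $\overline X$, with labels $W_i'$.

The conjugate of $D\Sigma$ is glued by $I^{-1}=\pi I$, so it is $D\overline\Sigma$. The meridians and their framings correspond. Thus conjugation takes $\ell(\Sigma)$ to $\ell(\overline\Sigma)$.

Composing a tube with $\pi$ composes blocks with $\mathsf p$ at that tube. Moreover, $\Theta$ matches the tensors $\Omega_k$ used in \eqref{double}. So, as a functional on $H^{\otimes n}$, the conjugate of $Z$ is $\overline{Z\circ(\Theta^{-1})^{\otimes n}}$.

\subsection*{Proof of (3)}
Let $\psi=\sum_\alpha\psi_\alpha\eta^\alpha$ be a block on a surface $X$ with tubes, expanded in the monomials $\eta^\alpha$ of $\Lambda$. Regard $X$ as a surface over $\Lambda\otimes1$, and $\overline X$ as a surface over $1\otimes\Lambda$. Sew each tube to its conjugate, and apply Theorem \ref{B}(3) to $\psi\otimes\bar\psi$.

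Consider the term of the multiple series with levels $k_1,\dots,k_n$. By \eqref{onb}, its coefficient of $\eta^\alpha\otimes\eta^\alpha$ is a phase times
\[
\sum|\psi_\alpha(e_1\otimes\dots\otimes e_n)|^2,
\]
where $e_i$ runs through an orthonormal basis of $W_i(k_i)$. The series converges absolutely on a polydisc with radii greater than $1$. So $\psi_\alpha\circ(r^{L_0})^{\otimes n}$ is a bounded functional for some $r>1$.

Apply this to $X^L$ and $X^R$. Every coefficient of $Z\in\ell(\Sigma)$ then has the form $Z'\circ(r^{-E})^{\otimes n}$, where $Z'$ is a bounded functional on $\mathcal H^{\otimes n}$. Raising indices turns $Z'$ into a Hilbert--Schmidt operator. The operator $r^{-E}$ is trace class, because the characters converge. This proves (3).

This factorization also shows that contraction with $\beta^{-1}$ converges absolutely, and that it agrees with composition or partial supertrace of the operators.

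\subsection*{Proof of (4)}
Choose $r>1$ such that the two tubes have discs of radius $r$. Take $\kappa$ from Proposition \ref{glue}. The same constants apply to the sewing of $A_t\sqcup A_t$ into $A_{t^2}$, for small $t$. By (1), the numbers $\kappa_Ms_M^2$ are then proportional to the numbers $s_M$. So $\kappa_M$ is a fixed nonzero multiple of $s_M^{-1}$. Hence $C_\kappa$ is a nonzero multiple of contraction with $\beta^{-1}$. Proposition \ref{glue} now gives (4) whenever every component of $\Sigma^\sharp$ has a tube.

\subsection*{Closed components}
For a closed component, define $\ell$ by adding an auxiliary tube. Lemma \ref{hole} identifies the lines for different choices canonically. Evaluation on $\one\otimes\one$ gives the partition function, which is a linear functional on this line. Contraction commutes with these evaluations. So (4) also holds when sewing produces a closed component. \qed

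\end{document}
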